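\documentclass[11pt,twoside,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\zz{{\mathbb Z}}
\def\cc{{\mathbb C}}
\def\cx{{\mathcal X}}
\def\cn{{\mathcal N}}
\def\cv{{\mathcal V}}
\def\cw{{\mathcal W}}
\def\cl{{\mathcal L}}
\def\be{{\mathbf e}}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\def\hp{H^p_{\rm at}({\mathcal X})}
\def\hone{H^1_{\rm at}({\mathcal X})}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Lipschitz Wavelets with Bounded Supports and
Characterizations of the Atomic Hardy Spaces $H^p$ on Spaces of
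Homogeneous Type
\footnotetext{\hspace{-0.35cm}
2020 {\it Mathematics Subject Classification}. Primary 42B30;
Secondary 42C40, 30L99, 46B15.
\endgraf {\it Key words and phrases}. doubling measure, Hardy space,
Lipschitz wavelet, bounded support, Markov inequality.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.2cm}

\begin{center}
\begin{minipage}{13cm}
{\small {\bf Abstract}\quad On an arbitrary metric measure space of
homogeneous type $(\cx,d,\mu)$, with upper dimension $n_0$, we construct
an orthonormal basis of wavelets which are Lipschitz continuous and have
bounded supports. This settles the support problem of Auscher and
Hyt\"onen and the regularity question of Hyt\"onen and Tapiola. This one
basis is unconditional in $\hp$ for every $p\in(n_0/(n_0+1),1]$ and
yields the wavelet characterizations which Fu and Yang obtained for $p=1$,
without their a priori convergence assumption. We also find all
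H\"older exponents that boundedly supported wavelets can have on a given
quasi-metric space and, on each unbounded non-atomic space, the exact
range of $p$ for which such wavelets characterize $\hp$.}
\end{minipage}
\end{center}

\section{Introduction}\label{s1}

\hskip\parindent On Euclidean spaces, membership in a Hardy space can be
read from the sizes of wavelet coefficients; see Meyer \cite{m92} and
Wojtaszczyk \cite{w97}. The theory is simplest for the compactly
supported wavelets of Daubechies \cite{d88}, which are themselves
multiples of atoms. This article provides such wavelets, and the
resulting theory, in the setting of Coifman and Weiss \cite{cw71,cw77}.

A \emph{space of homogeneous type} $(\cx,d,\mu)$ consists of a
quasi-metric space and a Borel measure for which the balls
$B(x,r):=\{y\in\cx:\ d(x,y)<r\}$ are measurable and
$$0<\mu(B(x,2r))\le C_{(\cx)}\mu(B(x,r))<\infty.$$
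When $d$ is a metric, we speak of a \emph{metric measure space of
homogeneous type}. The \emph{upper dimension} $n_0$ is the infimum of the
numbers $n>0$ for which there is a constant $C$ such that
\begin{equation}\label{e1.1}
\mu(B(x,\lambda r))\le C\lambda^n\mu(B(x,r)),\qquad
x\in\cx,\ r>0,\ \lambda\ge1.
\end{equation}

Auscher and Hyt\"onen \cite{ah13} constructed, on every space of
homogeneous type, orthonormal wavelets with exponential decay and some
small H\"older exponent $\theta>0$. They left the existence of boundedly
supported regular wavelets as an open problem. For metrics, Hyt\"onen and
Tapiola \cite{ht14} raised the question of Lipschitz wavelets and
obtained any prescribed $\theta<1$, with a basis depending on $\theta$.
To our knowledge, both problems have remained open.

Fu and Yang \cite{fy} proved that the wavelets of \cite{ah13} form an
unconditional basis of $\hone$ when $\cx$ is unbounded and non-atomic.
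Their main theorem concerns functions $f\in L^1(\cx)$ whose wavelet
expansion is assumed to converge to $f$ in $L^1(\cx)$. It says that
$f\in\hone$ is equivalent to the unconditional convergence of this
expansion, and to the integrability of any of three square functions.
After the work of Han, Li and Ward \cite{hlw} and of Han, Han and Li
\cite{hhl}, He et al.\ \cite{he19} characterized $\hp$ by wavelets for
$p\in(n/(n+\theta),1]$, with $n$ as in \eqref{e1.1}. In this way one can
approach the exponent $n_0/(n_0+1)$ by letting $\theta\to1$, but only by
changing the basis. For maximal function and Littlewood--Paley
characterizations, sharp ranges of $p$ are due to Alvarado and Mitrea
\cite{am15} on Ahlfors regular spaces and to Zhu et al.\ \cite{zhu} under
reverse doubling.

We solve both problems with a single construction: every metric measure
space of homogeneous type has an orthonormal basis of Lipschitz wavelets
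with bounded supports (Theorem \ref{t3.1}). For this basis, the
characterizations of Fu and Yang hold simultaneously for all
$p\in(n_0/(n_0+1),1]$, and no convergence of the expansion has to be
assumed (Theorem \ref{t5.1}). The space may be bounded and may have
atoms. The results are sharp. For a quasi-metric $\varrho$, boundedly
supported wavelets of H\"older exponent $\theta$ exist if and only if
$\varrho^\theta$ is equivalent to a metric (Theorem \ref{t6.2}), and
Theorem \ref{t6.3} gives a similar necessary and sufficient condition
on $p$.

In Euclidean spaces, the regularity of wavelets is tied to the
reproduction of polynomials. Our main new tool is a substitute for
polynomials on any doubling metric space. It is a space of Lipschitz
functions, of bounded dimension, which satisfies a Markov inequality
(compare Jonsson and Wallin \cite{jw}) and approximates bump functions at
all locations and scales where $\cx$ has enough points. The bound on its
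dimension comes from a compactness count in the spirit of Cheeger
\cite{c99} and Keith \cite{k04}, applied to a greedy selection like the
one studied in \cite{b11}. The Lov\'asz local lemma separates neighboring
choices, as it does in the embedding theorem of Naor and Neiman
\cite{nn}. We obtain orthogonality by adding localized functions, an idea
which goes back, on the line, to Donovan, Geronimo and Hardin \cite{dgh};
here it takes the form of a local Naimark dilation.

The article is arranged as follows.

In Section \ref{s2}, we construct the substitutes for polynomials. No
measure is involved there.

In Section \ref{s3}, we build a multiresolution analysis which reproduces
these functions, and derive the wavelets from it.

Sections \ref{s4} and \ref{s5} contain, respectively, the unconditional
basis property and the equivalent characterizations of $\hp$. Their
proofs follow the classical scheme of \cite{m92,w97,fy}, shortened by the
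bounded supports. Section \ref{s6} treats sharpness.

We close with some notation. We write $a\ls b$ if $a\le Cb$ for a
constant $C$ independent of the main parameters, and $a\sim b$ if
$a\ls b\ls a$. We put $V(x,r):=\mu(B(x,r))$, $t_+:=\max\{t,0\}$,
$\langle f,g\rangle:=\int fg\,d\mu$ and
$\|\cdot\|_p:=\|\cdot\|_{L^p(\cx)}$. For $S\subset\cx$, $\chi_S$ is its
indicator and $[f]_S$ is the Lipschitz constant of $f$ on $S$. A set is
\emph{$r$-separated} if its points have mutual distances at least $r$.
In Sections \ref{s2} and \ref{s3}, all functions are real-valued.

\section{Substitutes for Polynomials over $(\cx,d)$}\label{s2}

\hskip\parindent In this section $(\cx,d)$ is a \emph{geometrically
doubling} metric space: each ball is covered by a bounded number of balls
of half its radius. This holds whenever there is a doubling measure; see
\cite[pp.\,66--68]{cw71}. For each $r>0$, fix a maximal $r$-separated set
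$\cn_r$. Fix also an integer $N\ge2$ such that no ball of radius $100r$
contains more than $N$ points of an $r$-separated set.

For $z\in\cn_r$, the scale $r$ being clear from the context, let
$$B_z:=B(z,12r),\qquad B_z^*:=B(z,20r),\qquad \|f\|_z:=\sup_{B_z}|f|,$$
and let $\dist_z$ denote the distance in the seminorm $\|\cdot\|_z$. Let
$\cw_z$ be the set of functions $w$ which vanish outside $B(z,4r)$ and
satisfy $[w]_\cx\le1$ and $|w|\le4r$. For a linear space $F$ of
functions, set
$$\omega_z(F):=\frac1r\sup_{w\in\cw_z}\dist_z(w,F)\le4.$$

\begin{definition}\label{d2.1}
Given an integer $M\ge2$, put $\tau:=1/(4M)$. A point $z\in\cn_r$ is
\emph{rich} if $B(z,2r)$ contains a $\tau r$-separated set of $M$ points.
A linear space $F$ of bounded Lipschitz functions, with $1\in F$, is an
\emph{$(A,\sigma,R)$-Markov space} if
\begin{equation}\label{e2.1}
[e]_{B_z^*}\le\frac Ar\|e\|_z,\qquad e\in F,
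\end{equation}
for all $r\in\{R\sigma^k:\ k=0,1,\ldots\}$ and all rich $z\in\cn_r$.
\end{definition}

\begin{theorem}\label{t2.2}
There is an integer $D\ge2$, depending only on the geometric doubling
constant, with the following property. For each $M\ge D$ there are
$A\ge1$ and $\sigma\in(0,\tau/100]$, depending only on that constant and
on $M$, such that, for every $R>0$, some $(A,\sigma,R)$-Markov space $E$
satisfies $\dim E\le D$ and
\begin{equation}\label{e2.2}
\omega_z(E)<1/2
\end{equation}
for all $r\in\{R\sigma^k:\ k=0,1,\ldots\}$ and all rich $z\in\cn_r$.
\end{theorem}

We build $E$ by adding one function at a time. It is essential that the
constants
$$c_0:=10^{-4}N^{-2},\qquad \kappa:=\frac{c_0}{8N},\qquad
\eta:=\frac{\kappa}{64N}$$
do not change during this process, although $A$ and $\sigma$ do.

\begin{lemma}\label{l2.3}
Let $F$ be an $(A,\sigma,R)$-Markov space with $\dim F<M$, where $A\ge1$
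and $\sigma\in(0,1)$. There are $A'\ge1$ and an integer power
$\sigma'\le\tau/100$ of $\sigma$, depending only on $N$, $M$, $A$ and
$\sigma$, and a function $g$, such that $F':=F+\rr g$ is an
$(A',\sigma',R)$-Markov space. Moreover, for each $r=R(\sigma')^k$,
$k\ge0$, and each rich $z\in\cn_r$, there are $\widehat g\in F'$ and a
function $G$ on $B_z$ with
\begin{equation}\label{e2.3}
\dist_z(\widehat g,F)\ge\eta\,\omega_z(F)r,\quad
\|\widehat g-G\|_z\le\frac{\eta r}{10},\quad [G]_{B_z}\le3,\quad
\|G\|_z\le25r.
\end{equation}
\end{lemma}

\begin{proof}
Write $\omega_z:=\omega_z(F)$. We first note that
\begin{equation}\label{e2.4}
\omega_z\ge\tau/2\quad\text{if $z$ is rich}.
\end{equation}
Indeed, let $x_1,\ldots,x_M\in B(z,2r)$ be $\tau r$-separated. Since
$\dim F<M$, some nonzero functional $f\mapsto\sum_is_if(x_i)$ vanishes on
$F$. Testing it on
$\sum_i{\rm sgn}(s_i)(\tau r/2-d(\cdot,x_i))_+\in\cw_z$ gives
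\eqref{e2.4}.

Put $K:=25A+3$, choose a power
$\sigma'\le\min\{(200K^2)^{-1},\eta\tau/20\}$ of $\sigma$, and let
$r_k:=R(\sigma')^k$. We construct functions $g_k$, weights
$\lambda_k:\cx\to(0,1]$ and elements $e_{k,x}\in F$, $x\in\cx$, such that
\begin{align}
&[\log\lambda_k]_\cx\le\frac1{100r_k},\label{e2.5}\\
&[g_k-e_{k,x}]_{B(x,t)}\le\lambda_k(x)\Big(1+\frac t{20r_k}\Big),
\qquad 0<t\le20r_k.\label{e2.6}
\end{align}
Thus $\lambda_k$ bounds the local Lipschitz constant of $g_k$ modulo $F$.
The plan is to lower this bound wherever $g_k$ is too close to $F$,
without raising it anywhere else. Adding constants, we always arrange that
$e_{k,x}(x)=g_k(x)$. By \eqref{e2.5}, $\lambda_k(y)\le\frac54\lambda_k(x)$
when $d(x,y)\le20r_k$. We start with $g_0:=0$, $\lambda_0:=1$ and
$e_{0,x}:=0$.

\emph{Step 1. Definition of $g_{k+1}$ and $\lambda_{k+1}$.} Write
$r:=r_k$ and $\lambda_z:=\lambda_k(z)$. Call $z\in\cn_r$ \emph{flat} if it
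is rich and, for some $e_z\in F$, the function $h_z:=g_k-e_z$ satisfies
$\|h_z\|_z\le c_0\lambda_zr$. In this case \eqref{e2.6} gives
$\|e_z-e_{k,z}\|_z\le25\lambda_zr$. Hence, by \eqref{e2.1} and
\eqref{e2.6},
\begin{equation}\label{e2.7}
[h_z]_{B_z}\le(25A+2)\lambda_z.
\end{equation}
Let $\Theta(t):=\int_{-\infty}^t\min\{s_+,1\}\,ds$ and, for flat $z$,
$$u_z:=\frac14\Big(10-\frac{d(\cdot,z)}r\Big)\ \text{ on }\cx,\qquad
v_z:=u_z+\frac{h_z}{\lambda_zr}\ \text{ on }B_z.$$
Then $[v_z]_{B_z}\le K/r$ and $\Theta(v_z)\le3$. Also $v_z\ge1$ on
$B(z,5r)$ and $v_z\le0$ on $B_z\setminus B(z,11r)$. Extend $\Theta(v_z)$
and $a_z:=\kappa\Theta'(v_z)$ by zero outside $B_z$. Choose $w_z\in\cw_z$
with $\dist_z(w_z,F)\ge\omega_zr/2$. With numbers $t_z\in[-1,1]$ to be
chosen in Step 3, define
$$g_{k+1}:=g_k-\kappa\sum_{z\ \rm flat}\lambda_z
\Big(r\Theta(v_z)-\frac{t_zw_z}4\Big),\qquad
a:=\sum_{z\ \rm flat}a_z,\qquad
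\lambda_{k+1}:=\Big(1-\frac a4\Big)\lambda_k.$$
At each point at most $N$ terms are nonzero. So $0\le a\le N\kappa\le1/2$,
$[a]_\cx\le2N\kappa K/r\le K/r$ and
\begin{equation}\label{e2.8}
|g_{k+1}-g_k|\le5N\kappa\lambda_kr_k.
\end{equation}
In particular, $[\log\lambda_{k+1}]_\cx\le2K/r$, which gives \eqref{e2.5}
for $k+1$.

\emph{Step 2. Proof of \eqref{e2.6} for $k+1$.} Fix $x$ and
$t\le20r_{k+1}\le r/2$. Up to an additive constant, let
$$e_{k+1,x}:=(1-a(x))e_{k,x}+\sum_za_z(x)e_z.$$
Only those flat $z$ for which $B(x,t)$ meets $B(z,11r)$ matter, and for
them $B(x,t)\subset B_z$. As $\Theta'$ is $1$-Lipschitz,
$$[\Theta(v_z)-\Theta'(v_z(x))v_z]_{B(x,t)}\le K^2t/r^2.$$
Therefore, on $B(x,t)$,
$$g_{k+1}-e_{k+1,x}=(1-a(x))(g_k-e_{k,x})
+\sum_z\frac{\lambda_z}4\big\{a_z(x)d(\cdot,z)+\kappa t_zw_z\big\}+q,$$
where $[q]_{B(x,t)}\le K^2\lambda_k(x)t/r$. If $w_z$ does not vanish on
$B(x,t)$, then $x\in B(z,5r)$ and $a_z(x)=\kappa$. So the expression in
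braces always has Lipschitz constant at most $2a_z(x)$ on $B(x,t)$. It
follows that
\begin{align*}
[g_{k+1}-e_{k+1,x}]_{B(x,t)}
&\le\lambda_k(x)\Big(1-a(x)+\frac58a(x)+(K^2+1)\frac tr\Big)\\
&\le\lambda_{k+1}(x)\Big(1+2(K^2+1)\frac tr\Big),
\end{align*}
and \eqref{e2.6} for $k+1$ follows from the choice of $\sigma'$.
Furthermore, $e_z-e_{k,x}=(g_k-e_{k,x})-h_z$, so \eqref{e2.6} and
\eqref{e2.7} give the telescoping bound
\begin{equation}\label{e2.9}
[e_{k+1,x}-e_{k,x}]_{B(x,r_k)}\le2Ka(x)\lambda_k(x)
=8K\big(\lambda_k(x)-\lambda_{k+1}(x)\big).
\end{equation}

\emph{Step 3. Choice of the $t_z$.} We arrange that
\begin{equation}\label{e2.10}
\dist_z(g_{k+1},F)\ge2\eta\lambda_z\omega_zr
\quad\text{for every rich }z\in\cn_r.
\end{equation}
If $z$ is rich but not flat, then, by \eqref{e2.8}, the left side is at
least $(c_0-7N\kappa)\lambda_zr=N\kappa\lambda_zr$, which suffices.

To treat flat points, choose the $t_z$ independently and uniformly in
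$[-1,1]$. Fix a flat $z$ and all variables except $t_z$. If \eqref{e2.10}
fails for two values $t$ and $t'$ of $t_z$, then the triangle inequality
gives $|t-t'|\kappa\lambda_z\omega_zr/8\le4\eta\lambda_z\omega_zr$, that
is, $|t-t'|\le1/(2N)$. Hence \eqref{e2.10} fails at $z$ with probability
at most $1/(4N)$. This event depends only on the $t_y$ with $d(y,z)<16r$,
so it is independent of the family of all but at most $N$ of the other
events. The Lov\'asz local lemma \cite{el} states that, under these two
conditions, any finitely many of the events are avoided with positive
probability. Each inequality \eqref{e2.10} defines a closed subset of a
compact product of intervals, so they can all be satisfied at once.

\emph{Step 4. The limit.} By \eqref{e2.8}, $g_k$ converges uniformly to a
bounded function $g$, and
\begin{equation}\label{e2.11}
|g-g_m|\le\lambda_mr_m/2,\qquad m\ge0.
\end{equation}
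Let $z\in\cn_{r_k}$. We claim that $[g-g_k]_{B_z^*}\le C\lambda_k(z)$,
where $C$ depends only on $K$ and $\sigma'$. Take distinct
$x,y\in B_z^*$. If $d(x,y)\ge r_k$, use \eqref{e2.11}. Otherwise choose
$m\ge k$ with $r_{m+1}\le d(x,y)<r_m$ and write
$$g-g_k=(g-g_m)+(g_m-e_{m,x})+(e_{m,x}-e_{k,x})-(g_k-e_{k,x}).$$
By \eqref{e2.11}, \eqref{e2.6}, the sum of the bounds \eqref{e2.9}, and
\eqref{e2.6}, respectively, each term has increment at most
$C\lambda_k(z)d(x,y)$ between $x$ and $y$. This proves the claim. Taking
$k=0$, we see that $g$ is Lipschitz.

Now let $z$ be rich, use the notation of Step 1, and put
$$\widehat g:=\frac{g-e_{k,z}}{\lambda_z},\qquad
G:=\frac1{\lambda_z}\Big\{g_k-e_{k,z}-\kappa\sum_{y\ \rm flat}\lambda_y
\Big(r\Theta(u_y)-\frac{t_yw_y}4\Big)\Big\}.$$
By \eqref{e2.11}, $\|g-g_{k+1}\|_z\le\sigma'\lambda_zr$. Together with
\eqref{e2.10} and \eqref{e2.4}, this gives the first inequality in
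\eqref{e2.3}. At most $N$ points $y$ contribute on $B_z$ to the sums
defining $G$ and $g_{k+1}$, and they satisfy $\lambda_y\le2\lambda_z$. The
last two inequalities in \eqref{e2.3} thus follow from \eqref{e2.6}. Since
$|\Theta(v_y)-\Theta(u_y)|\le c_0$, we also have
$$\|\widehat g-G\|_z\le(2N\kappa c_0+\sigma')r\le\eta r/10.$$

Finally, $[\widehat g]_{B_z^*}\le C+2$ and $\|\widehat g\|_z\le26r$. Write
$e\in F'$ as $e=f+s\widehat g$ with $f\in F$. Then
$\|e\|_z\ge|s|\eta\tau r/2$ and $\|f\|_z\le\|e\|_z+26|s|r$. Applying
\eqref{e2.1} to $f$, we obtain \eqref{e2.1} for $e$ with a constant $A'$
of the required kind. This finishes the proof of Lemma \ref{l2.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2.2}]
Consider a family of functions $G$ on $B_z$, with $[G]_{B_z}\le3$ and
$\|G\|_z\le25r$, which is $\eta r/4$-separated for $\|\cdot\|_z$. Its
members are distinguished by their values, rounded to multiples of
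$\eta r/100$, on a maximal $\eta r/100$-separated subset of $B_z$. Hence
the family has fewer than $D-1$ members, for some $D$ depending only on the
geometric doubling constant.

Let $M\ge D$. The constants form a $(1,1/2,R)$-Markov space $E_0$.
Applying Lemma \ref{l2.3} repeatedly, we obtain
$E_0\subset E_1\subset\cdots\subset E_{D-1}=:E$. The scales attached to
$E$ belong to the scales of all the earlier spaces. Suppose that
$\omega_z(E)\ge1/2$ for a rich $z$ at one of these scales. Then
$\omega_z(E_j)\ge1/2$ for all $j$. By \eqref{e2.3}, the functions
$\widehat g_j\in E_j$, $1\le j\le D-1$, are $\eta r/2$-separated, and so
the corresponding $D-1$ functions $G_j$ are $\eta r/4$-separated. This
contradiction proves Theorem \ref{t2.2}.
\end{proof}

\section{Lipschitz Wavelets with Bounded Supports over $(\cx,d,\mu)$}
\label{s3}

\hskip\parindent From now on, unless stated otherwise, $(\cx,d,\mu)$ is
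any metric measure space of homogeneous type. Recall that
$\mu(\cx)<\infty$ if and only if $\cx$ is bounded
\cite[Lemma 8.1]{ah13}.

\begin{theorem}\label{t3.1}
There are $\delta\in(0,1)$ and $C>0$, depending only on $C_{(\cx)}$, and
families $\Psi_k$, $k\in\zz$, of real functions with integral zero, such
that:
\begin{enumerate}
\item[\rm(i)] each $\psi\in\Psi_k$ has a center $z_\psi\in\cn_{\delta^k}$
and vanishes outside $B_\psi:=B(z_\psi,100\delta^k)$, and at most $C$
members of $\Psi_k$ have the same center;
\item[\rm(ii)] $\sup|\psi|+\delta^k[\psi]_\cx\le C\mu(B_\psi)^{-1/2}$ for
all $\psi\in\Psi_k$;
\item[\rm(iii)] the union of the $\Psi_k$, together with the constant
$\mu(\cx)^{-1/2}$ if $\cx$ is bounded, is an orthonormal basis $\Psi$ of
$L^2(\cx)$.
\end{enumerate}
Moreover, there are orthonormal families $\Phi_k$ satisfying {\rm(i)} and
{\rm(ii)} such that the operators
$P_kh:=\sum_{f\in\Phi_k}\langle h,f\rangle f$, defined for locally
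integrable $h$, satisfy
\begin{equation}\label{e3.1}
P_k1=1,\qquad P_{k+1}h-P_kh=\sum_{\psi\in\Psi_k}\langle h,\psi\rangle\psi.
\end{equation}
If $\cx$ is bounded, $P_kh$ is the mean of $h$ for all sufficiently
negative $k$.
\end{theorem}

We prepare the proof with two lemmas. Take $D$ from Theorem \ref{t2.2},
put $M:=3N^2D$, and let $\tau$, $A$ and $\sigma$ be the resulting
constants. Let $\delta\le\sigma/100$ be a power of $\sigma$, to be fixed
later. We first work with the levels $|k|\le J$, where $J$ is a positive
integer, and let $E$ be the space given by Theorem \ref{t2.2} for
$R:=\delta^{-J}$. Until $\delta$ is fixed, implicit constants depend only
on $C_{(\cx)}$, and in particular not on $\delta$ or $J$.

Two points belong to the same \emph{$r$-class} if they can be joined by a
finite chain with steps shorter than $\tau r$. The classes are open, and
distinct classes are at distance at least $\tau r$. Let $\Omega_r$ be the
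union of the $r$-classes which meet $B_z$ for some rich $z\in\cn_r$. The
other classes are called \emph{$r$-islands}.

We call a function $u$ \emph{$r$-smooth} if $|u|\ls1$ and, for every
$x\in\cx$, there is $e\in E$ such that
$$[e]_{B(x,r)}\ls1/r,\qquad
|u(y)-e(y)|\ls(d(x,y)/r)^2\quad\text{for }y\in B(x,r).$$
Then $[u]_\cx\ls1/r$, and $u$ is also $\sigma r$-smooth. The indicator of
a union of $r$-classes is $r$-smooth. By Taylor's formula and $1\in E$, a
fixed $C^2$ function of boundedly many $r$-smooth functions is $r$-smooth.

\begin{lemma}\label{l3.2}
Let $r=R\sigma^j$ with $j\ge0$.
\begin{enumerate}
\item[\rm(i)] Every $r$-island has diameter less than $r$.
\item[\rm(ii)] For every $z\in\cn_r$, there is an $r$-smooth $b_z$ with
$\chi_{B(z,r)}\le b_z\le\chi_{B(z,4r)}$.
\item[\rm(iii)] There are $r$-smooth functions $\phi_z\ge0$, indexed by the
rich $z\in\cn_r$, such that $\sum_z\phi_z=\chi_{\Omega_r}$, $\phi_z=0$
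outside $B(z,18r)$, and $\phi_z\ge N^{-2}$ on $\Omega_r\cap B(z,13r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the class of $x$ has diameter at least $r$. Following a chain
from $x$, we find, for each $i\in\{0,\ldots,M-1\}$, a point whose distance
to $x$ lies in $[2i\tau r,(2i+1)\tau r)$. Hence every $z\in\cn_r$ with
$d(x,z)<r$ is rich. This gives (i), and it also shows that the balls
$B(z,13r)$ with $z$ rich cover $\Omega_r$.

If $z$ is not rich, all classes meeting $B(z,r)$ therefore have diameter
less than $r$, and we let $b_z$ be the indicator of their union. If $z$ is
rich, \eqref{e2.2} provides $e\in E$ with
$\|e-(4r-d(\cdot,z))_+\|_z\le r/2$, and $[e]_{B_z}\le5A$ by \eqref{e2.1}.
Fix a smooth $\zeta:\rr\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on
$[2,\infty)$. Then $b_z:=\chi_{B_z}\zeta(e/r)$ satisfies (ii).

For rich $z$, let $\beta_z$ be the sum of the $b_y$ with
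$y\in\cn_r\cap B(z,14r)$. Then $\beta_z\ge1$ on $B(z,13r)$, and
$\beta:=\sum_z\beta_z$ satisfies $1\le\beta\le N^2$ on $\Omega_r$. The
functions $\phi_z:=\chi_{\Omega_r}\beta_z/\beta$ satisfy (iii), which
finishes the proof of Lemma \ref{l3.2}.
\end{proof}

On islands the Markov inequality is not available, so we flatten functions
there. For $-J\le k\le J+1$, define $\Pi_kh(x)$ as follows. If $x$ lies in
a $\delta^j$-island for some $j\in[k,J]$, take the smallest such $j$ and
let $\Pi_kh(x)$ be the mean of $h$ over that island $Y(x)$. Otherwise let
$\Pi_kh(x):=h(x)$ and $Y(x):=\{x\}$.

\begin{lemma}\label{l3.3}
If $S'$ contains the open $\delta^k$-neighborhood of $S$, then
$$\sup_S|\Pi_kh-h|\le\delta^k[h]_{S'},\qquad
[\Pi_kh]_S\le(1+2/\tau)[h]_{S'}.$$
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{l3.2}(i). Since the partitions
into classes are nested, the sets $Y(x)$ partition $\cx$. If
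$Y(x)\ne Y(y)$, then both have diameter at most $d(x,y)/\tau$, again by
Lemma \ref{l3.2}(i). This gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3.1}]
Let $P_{J+1}$ be the identity. For $k=J,J-1,\ldots,-J$, we construct
orthonormal families $\Phi_k$, with associated operators $P_k$, such that:
\begin{enumerate}
\item[(a)] each $f\in\Phi_k$ has a center $z_f\in\cn_{\delta^k}$ and
vanishes outside $B(z_f,40\delta^k)$, and each center is used $\ls1$ times;
\item[(b)] $\sup|f|+\delta^k[f]_\cx\le LV(z_f,\delta^k)^{-1/2}$ for
$f\in\Phi_k$;
\item[(c)] $P_{k+1}f=f$ for $f\in\Phi_k$, and $P_ke=\Pi_ke$ for $e\in E$.
\end{enumerate}
The constant $L$ is chosen in Step 4. We assume that $L\delta\le1$, and
implicit constants will not depend on $L$.

Suppose that level $k+1$ has been treated, and write $r:=\delta^k$,
$P:=P_{k+1}$, $\Pi:=\Pi_{k+1}$ and $\Omega:=\Omega_r$. Then $P^2=P$, so
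$Pe=P\Pi e=\Pi e$ for $e\in E$. By (a), $P$ enlarges supports by at most
$80\delta r<\sigma r$. As $\sigma<\tau$, it commutes with multiplication
by the indicator of any union of $r$-classes.

\emph{Step 1. An estimate for $P$.} Call $w$ \emph{$T$-admissible} if
$\sup|w|+r[w]_\cx\le T$ and, for each $x$, there are $e',e''\in E$ with
$$[e']_{B(x,\sigma r)}+[e'']_{B(x,\sigma r)}\le T/r,\qquad
|w-e'-\Pi e''|\le T\delta^2\ \text{ on }B(x,100\delta r).$$
We claim that, for such $w$,
\begin{equation}\label{e3.2}
\sup|Pw-w|\ls T\delta,\qquad [Pw]_\cx\ls T/r.
\end{equation}
This is trivial if $k=J$. Otherwise put $q:=w-e'-\Pi e''$, so that
$Pw=\Pi(e'+e'')+Pq$. Boundedly many $f\in\Phi_{k+1}$ are nonzero somewhere
on $B(x,\delta r)$. They vanish outside $B(x,100\delta r)$ and have
$L^2$ norm one, so $|\langle q,f\rangle|\ls T\delta^2V(z_f,\delta r)^{1/2}$.
By (b) and $L\delta\le1$,
$$|Pq(x)|\ls LT\delta^2\le T\delta,\qquad
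[Pq]_{B(x,\delta r)}\ls LT\delta/r\le T/r.$$
Since $Pw-w=(\Pi e'-e')+Pq-q$, Lemma \ref{l3.3} gives the first bound in
\eqref{e3.2}. It also gives $[Pw]_{B(x,\delta r)}\ls T/r$. For points at
distance at least $\delta r$, the second bound follows from the first and
from $[w]_\cx\le T/r$.

\emph{Step 2. Auxiliary spaces.} To each rich $y\in\cn_r$ we assign $3ND$
points of $B(y,2r)$, so that all assigned points together are
$\tau r/2$-separated. This can be done for one $y$ after another. Indeed,
$y$ has $M=3N^2D$ candidates which are $\tau r$-separated, at most
$3ND(N-1)$ earlier points can interfere, and each of these excludes at most
one candidate.

For each assigned point $\xi$, Lemma \ref{l3.2}(ii) at the scale $\sigma r$
gives a $\sigma r$-smooth function $b^\xi$ which vanishes outside
$B(\xi,5\sigma r)$ and equals $1$ on a ball of radius $\sigma r$. It is
$T$-admissible with $T\ls1$. By \eqref{e3.2}, if $\delta$ is small, then
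$Pb^\xi\ge1/2$ on that ball, and so
\begin{equation}\label{e3.3}
\|Pb^\xi\|_2^2\gs V(\xi,r).
\end{equation}
The functions $Pb^\xi$ live on the disjoint balls $B(\xi,6\sigma r)$.
Those belonging to $y$ thus span a space of dimension $3ND$, whose
elements vanish outside $B(y,3r)\subset\Omega$. In this space,
orthogonality to all the functions
\begin{equation}\label{e3.4}
P(\phi_z\Pi e),\qquad z\text{ rich},\ e\in E,
\end{equation}
amounts to at most $ND$ linear conditions, because $P(\phi_z\Pi e)$
vanishes outside $B(z,19r)$. So it contains two mutually orthogonal
subspaces $Z_y$ and $Z_y'$, each of dimension $ND$, which are orthogonal to
all the functions \eqref{e3.4}.

\emph{Step 3. The family $\Phi_k$.} For a family $\be=(e_z)$ of elements of
$E$, indexed by the rich points of $\cn_r$, define
$$u(\be):=P\Big(\sum_z\phi_z\Pi e_z\Big),\qquad
q_y(\be):=\int\phi_y|\Pi e_y-u(\be)|^2\,d\mu.$$
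The nonnegative quadratic form $q_y$ depends only on the $e_z$ with
$d(z,y)<37r$, so its rank is at most $ND$. Hence there is a linear map
$T_y$ of these variables into $Z_y$ with $\|T_y\be\|_2^2=q_y(\be)$. Put
$$\iota(\be):=u(\be)+\sum_yT_y\be.$$
Let $\be$ be finitely supported. Since $P$ is an orthogonal projection,
$u(\be)$ vanishes outside $\Omega$, and $\sum_y\phi_y=\chi_\Omega$,
expanding the squares gives
$$\sum_yq_y(\be)=\sum_y\int\phi_y|\Pi e_y|^2\,d\mu-\|u(\be)\|_2^2.$$
By the orthogonality arranged in Step 2, we conclude that
\begin{equation}\label{e3.5}
\|\iota(\be)\|_2^2=\sum_z\int\phi_z|\Pi e_z|^2\,d\mu.
\end{equation}

Let $\iota_ze$ be the image of the family which equals $e$ at $z$ and zero
elsewhere. It vanishes outside $\Omega\cap B(z,40r)$. Polarizing
\eqref{e3.5}, we see that the spaces $\iota_zE$ are mutually orthogonal.
Let $\Phi_k'$ consist of an orthonormal basis of each $\iota_zE$, with
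center $z$. Let $\Phi_k$ consist of $\Phi_k'$ and the functions
$\mu(Y)^{-1/2}\chi_Y$, where $Y$ is an $r$-island; as the center we take a
point of $\cn_r$ within distance $r$ of $Y$. The separation of the islands
and $\dim E\le D$ give (a). All these functions are fixed by $P$.

If $e_z=e$ for all $z$, then $u(\be)=P(\chi_\Omega\Pi e)=\chi_\Omega\Pi e$
and every $q_y(\be)$ is zero. Thus
$$\chi_\Omega\Pi e=\sum_z\iota_ze,$$
the sum being locally finite. For $f\in\Phi_k'$ we have
$\langle e,f\rangle=\langle Pe,f\rangle=\langle\chi_\Omega\Pi e,f\rangle$.
Hence $P_ke=\Pi e$ on $\Omega$. On an $r$-island, $P_ke$ is the mean of
$e$. Therefore $P_ke=\Pi_ke$, and (c) holds.

\emph{Step 4. Proof of {\rm(b)}.} An island contains a ball of radius
$\tau r$ and is at distance at least $\tau r$ from its complement. So the
island functions satisfy (b) with a constant $\ls1$ in place of $L$.

Let $f=\iota_ze\in\Phi_k'$ and $T:=V(z,r)^{-1/2}$. Choose $x\in B_z$ with
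$|e(x)|\ge\frac34\|e\|_z$, put $\epsilon:=\min\{\tau,1/(4A)\}$, and assume
that $\delta\le1/(4A)$. By \eqref{e2.1} and Lemma \ref{l3.3},
$|\Pi e|\ge\|e\|_z/4$ on $B(x,\epsilon r)\subset\Omega\cap B(z,13r)$. Now
\eqref{e3.5} and Lemma \ref{l3.2}(iii) give $\|e\|_z\ls T$. Consequently,
$e$ on $B_z^*$ and $\Pi e$ on $B(z,19r)$ have size $\ls T$ and Lipschitz
constant $\ls T/r$.

The function $\phi_z\Pi e$ is $CT$-admissible with $C\ls1$. Indeed, if it
does not vanish on $B(x,100\delta r)$, then $B(x,\sigma r)\subset B(z,19r)$
and we write
$$\phi_z\Pi e=\phi_z(x)\Pi e+\Pi e(x)\big(\phi_z-\phi_z(x)\big)
+\big(\phi_z-\phi_z(x)\big)\big(\Pi e-\Pi e(x)\big).$$
On $B(x,100\delta r)$, the last term is $O(T\delta^2)$. By the smoothness
of $\phi_z$, the middle term differs there by $O(T\delta^2)$ from some
$e'\in E$ with $[e']_{B(x,\sigma r)}\ls T/r$. The first term is $\Pi e''$
with $e'':=\phi_z(x)e$.

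By definition, $f=Pw$ with $w=\phi_z\Pi e+\sum_\xi s_\xi b^\xi$, where the
sum has boundedly many terms, all with $\xi\in B(z,40r)$. Since $\|f\|_2=1$,
orthogonality and \eqref{e3.3} give $|s_\xi|\ls T$. So $w$ is
$CT$-admissible, and \eqref{e3.2} shows that $\sup|f|+r[f]_\cx\ls T$. None
of these implicit constants depends on $L$ or $\delta$. We let $L$ be the
resulting constant, and then fix $\delta\le1/L$ small enough for the
requirements above. This closes the induction. Implicit constants may now
depend on $\delta$.

\emph{Step 5. The wavelets.} Let $-J\le k<J$, and let $\cv_k$ be the closed
span of $\Phi_k$. By (c), $\cv_k\subset\cv_{k+1}$. To the at most $D$
functions $f\in\Phi_k'$ with center $y$, assign orthonormal vectors
$f^\sharp\in Z_y'$. The $f^\sharp$ form an orthonormal family in
$\cv_{k+1}$ which is orthogonal to $\cv_k$. Let $\cv_k^\sharp$ be the
closed span of the $f^\sharp$ and the indicators of the $r$-islands.

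Split $\Phi_{k+1}$ into finite groups. For each rich $y\in\cn_r$, one group
consists of the functions living on the balls $B(\xi,6\sigma r)$ that
belong to $y$; its span contains $Z_y'$. For each $r$-island $Y$, one group
consists of the functions living on $Y$; its span contains $\chi_Y$. Each
remaining function forms a group by itself. Taking orthogonal complements
within the span of each group, we get an orthonormal basis $\mathcal H$ of
$\cv_{k+1}\ominus\cv_k^\sharp$. Each $h\in\mathcal H$ vanishes outside
$B(z,3r)$ for some $z\in\cn_r$.

Let $U$ be the unitary operator on $\cv_{k+1}$ which interchanges $f$ and
$f^\sharp$ for every $f\in\Phi_k'$ and fixes all vectors orthogonal to
these. It maps $\cv_k^\sharp$ onto $\cv_k$. Hence the functions
$$Uh=h-\sum_{f\in\Phi_k'}\langle h,f\rangle(f-f^\sharp),
\qquad h\in\mathcal H,$$
form an orthonormal basis $\Psi_k$ of $\cv_{k+1}\ominus\cv_k$. The function
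$Uh$ vanishes outside $B(z,83r)$, and we take $z$ as its center. It is a
unit vector in the span of the boundedly many members of $\Phi_{k+1}$ which
do not vanish on this ball. This gives (i) and (ii). Both identities in
\eqref{e3.1} now hold, and
$\langle1,\psi\rangle=\langle P_k1,\psi\rangle=0$ for $\psi\in\Psi_k$.

\emph{Step 6. The limit $J\to\infty$.} The sets $\cn_{\delta^k}$ and all
the bounds are independent of $J$, and balls are totally bounded. By the
Arzel\`a--Ascoli theorem and a diagonal argument, we may pass to a
subsequence along which, for every $k$ and every center, the numbers of
functions in $\Phi_k$ and in $\Psi_k$ are eventually constant and these
functions converge uniformly. All sums involved are locally finite. So (i),
(ii), \eqref{e3.1}, the vanishing integrals and the orthonormality of
$\Phi_k\cup\bigcup_{j\ge k}\Psi_j$ pass to the limit.

Let $h$ be a Lipschitz function with bounded support; such functions are
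dense in $L^2(\cx)$. From $P_k1=1$ we get $|P_kh-h|\ls\delta^k[h]_\cx$, so
$P_kh\to h$ uniformly and in $L^2(\cx)$ as $k\to\infty$. If $\cx$ is
unbounded and $x_0$ is fixed, then, as $k\to-\infty$,
$$\|P_kh\|_2^2\ls\|h\|_1^2/V(x_0,\delta^k)\to0.$$
If $\cx$ is bounded and $\tau\delta^k>\diam\cx$, then $\cx$ is itself an
island and $P_kh$ is the mean of $h$. Together with \eqref{e3.1}, this
proves (iii) and finishes the proof of Theorem \ref{t3.1}.
\end{proof}

The endpoint regularity also has a consequence for the Lipschitz-free space
$\mathcal F(\cx)$, the canonical predual of the space of Lipschitz
functions modulo constants. For doubling $\cx$, Lancien and Perneck\'a
\cite{lp} proved that it has the bounded approximation property.

\begin{corollary}\label{c3.4}
If $\cx$ is a compact geometrically doubling metric space, then
$\mathcal F(\cx)$ has a Schauder basis.
\end{corollary}

\begin{proof}
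By \cite{vk}, $\cx$ carries a doubling measure $\mu$. Order the measures
$\psi\,d\mu\in\mathcal F(\cx)$, $\psi\in\bigcup_k\Psi_k$, by increasing
level. They are biorthogonal to the wavelets. Their span is dense, since
only constants annihilate them. The adjoints of the partial sum operators
have the form $h\mapsto P_kh+\sum_{\psi\in\Gamma}\langle h,\psi\rangle\psi$
with $\Gamma\subset\Psi_k$. Such an operator fixes constants. By (i) and
(ii) of Theorem \ref{t3.1}, it therefore changes $h$ by
$O(\delta^k[h]_\cx)$, and its output has Lipschitz constant $\ls[h]_\cx$ on
each ball of radius $\delta^k$. So the partial sum operators are uniformly
bounded, as required.
\end{proof}

\section{An Unconditional Basis of $\hp$}\label{s4}

\hskip\parindent We use the following definition from \cite{cw77}.

\begin{definition}\label{d4.1}
Let $p\in(0,1]$ and $\alpha:=1/p-1$. An \emph{atom} is a function $a$ with
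integral zero which vanishes outside a ball $B$ and satisfies
$\|a\|_2\le\mu(B)^{1/2-1/p}$. If $\cx$ is bounded, the constant
$\mu(\cx)^{-1/p}$ is also an atom. For $p<1$, let $\cl_\alpha$ be the space
of functions $\varphi$ such that $|\varphi(x)-\varphi(y)|\le C\mu(B)^\alpha$
whenever $x$ and $y$ lie in a ball $B$. It is normed by the best constant
$C$, to which $\mu(\cx)^{-1/p}|\int\varphi\,d\mu|$ is added if $\cx$ is
bounded. The space $\hp$ consists of the sums $f=\sum_js_ja_j$, with atoms
$a_j$ and $\sum_j|s_j|^p<\infty$, taken in $(\cl_\alpha)^*$ if $p<1$ and in
$L^1(\cx)$ if $p=1$. One sets $\|f\|_{\hp}^p:=\inf\sum_j|s_j|^p$.
\end{definition}

The space $\hp$ is complete, since any series with
$\sum_j\|f_j\|^p_{\hp}<\infty$ converges in it. In this section and the
next, we fix the basis $\Psi$ of Theorem \ref{t3.1}, which does not depend
on $p$, and we let
$$p\in\Big(\frac{n_0}{n_0+1},1\Big].$$
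We can then choose $n$ in \eqref{e1.1} with $\gamma:=1-n\alpha>0$. By
\eqref{e1.1}, Lipschitz functions with bounded support belong to
$\cl_\alpha$ when $p<1$. Hence the coefficients
$\widehat f:=(\langle f,\psi\rangle)_{\psi\in\Psi}$ are continuous
functionals of $f\in\hp$.

For the constant member of $\Psi$, if there is one, put $B_\psi:=\cx$. A
family of measurable sets $W_\psi\subset B_\psi$ is called \emph{thick} if
$\inf_\psi\mu(W_\psi)/\mu(B_\psi)>0$; implicit constants may depend on this
infimum. For $c=(c_\psi)_{\psi\in\Psi}\subset\cc$, let
$$S(c):=\Big(\sum_\psi|c_\psi|^2\frac{\chi_{B_\psi}}{\mu(B_\psi)}\Big)^{1/2},
\qquad
S_W(c):=\Big(\sum_\psi|c_\psi|^2\frac{\chi_{W_\psi}}{\mu(B_\psi)}\Big)^{1/2}.$$

\begin{lemma}\label{l4.2}
For $f\in\hp$, one has $\|S(\widehat f)\|_p\ls\|f\|_{\hp}$. Moreover, the
linear span of $\Psi$ is dense in $\hp$.
\end{lemma}

\begin{proof}
It suffices to consider an atom $a$, and the constant atom is trivial. Let
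$a$ be associated with $B=B(x,r)$, where $\delta^{l+1}<r\le\delta^l$. The
part of $S(\widehat a)$ which comes from the levels $k\ge l$ vanishes
outside $B(x,201\delta^l)$ and has $L^2$ norm at most $\|a\|_2$. By
H\"older's inequality, its $L^p$ quasi-norm is $\ls1$. At a level $k<l$,
boundedly many coefficients are nonzero. Since $a$ has integral zero and
$\|a\|_1\le\mu(B)^{-\alpha}$, they satisfy
\begin{equation}\label{e4.1}
|\langle a,\psi\rangle|\,\mu(B_\psi)^{1/p-1/2}
\ls\delta^{l-k}\Big(\frac{V(x,\delta^k)}{\mu(B)}\Big)^\alpha
\ls\delta^{(l-k)\gamma}.
\end{equation}
Summing the $p$-th powers, we obtain $\|S(\widehat a)\|_p\ls1$.

The estimate \eqref{e4.1} also holds for the members of $\Phi_k$. For
$k<l$, the function $P_ka$ has integral zero and vanishes outside
$B(x,201\delta^k)$. So $\|P_ka\|_{\hp}\ls\delta^{(l-k)\gamma}\to0$ as
$k\to-\infty$. The wavelet expansion of $a-P_ka$ converges in $L^2(\cx)$,
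and its terms have integral zero and vanish outside the same ball. Hence it
converges in $\hp$. This finishes the proof of Lemma \ref{l4.2}.
\end{proof}

\begin{lemma}\label{l4.3}
If $(W_\psi)$ is thick and $c$ has finite support, then
$f:=\sum_\psi c_\psi\psi$ satisfies
$$\|f\|_p+\|f\|_{\hp}\ls\|S_W(c)\|_p.$$
\end{lemma}

\begin{proof}
A constant term is a multiple of an atom, with a coefficient of size
$\ls\|S_W(c)\|_p$, so we may discard it. For $j\in\zz$, let
$O_j:=\{S_W(c)>2^j\}$, and let $\Gamma_j$ be the set of all $\psi$ with
$c_\psi\ne0$ and
$$\mu(W_\psi\cap O_j)>\mu(W_\psi)/2\ge\mu(W_\psi\cap O_{j+1}).$$
The $\Gamma_j$ partition the support of $c$. By the Vitali lemma, we can
choose disjoint balls $B_{j,i}$ among the $B_\psi$, $\psi\in\Gamma_j$, and
split $\Gamma_j$ into sets $\Gamma_{j,i}$ such that
$B_\psi\subset3B_{j,i}$ for $\psi\in\Gamma_{j,i}$. By doubling and
thickness, $\sum_i\mu(3B_{j,i})\ls\mu(O_j)$. The function
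$f_{j,i}:=\sum_{\psi\in\Gamma_{j,i}}c_\psi\psi$ has integral zero, vanishes
outside $3B_{j,i}$, and satisfies
$$\|f_{j,i}\|_2^2=\sum_{\psi\in\Gamma_{j,i}}|c_\psi|^2
\ls\int_{3B_{j,i}\setminus O_{j+1}}S_W(c)^2\,d\mu\ls4^j\mu(3B_{j,i}).$$
So it is $C2^j\mu(3B_{j,i})^{1/p}$ times an atom. Since atoms have $L^p$
quasi-norm at most one and $\sum_j2^{jp}\mu(O_j)\ls\|S_W(c)\|_p^p$, Lemma
\ref{l4.3} follows.
\end{proof}

\begin{theorem}\label{t4.4}
For every $p\in(n_0/(n_0+1),1]$, the family $\Psi$ is an unconditional
basis of $\hp$.
\end{theorem}

\begin{proof}
Let $f\in\hp$. By Lemmas \ref{l4.2} and \ref{l4.3} and dominated
convergence, the series $\sum_\psi\langle f,\psi\rangle\psi$ converges
unconditionally in $\hp$ and defines a bounded operator. This operator is
the identity on the dense span of $\Psi$, hence on $\hp$. The coefficients
are unique because the functionals $\langle\cdot,\psi\rangle$ are
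continuous and biorthogonal to $\Psi$.
\end{proof}

\section{Equivalent Wavelet Characterizations of $\hp$}\label{s5}

\hskip\parindent We can now prove the characterization announced in the
introduction.

\begin{theorem}\label{t5.1}
Assume that $(\cx,d,\mu)$ is a metric measure space of homogeneous type,
$\Psi$ is the basis of Theorem \ref{t3.1}, and $(W_\psi)$ is any thick
family. For $p\in(n_0/(n_0+1),1]$ and
$c=(c_\psi)_{\psi\in\Psi}\subset\cc$, these five conditions are equivalent:
\begin{enumerate}
\item[\rm(i)] $c=\widehat f$ for some $f\in\hp$;
\item[\rm(ii)] $\sum_\psi c_\psi\psi$ converges unconditionally in
$L^p(\cx)$;
\item[\rm(iii)] $(\sum_\psi|c_\psi|^2|\psi|^2)^{1/2}\in L^p(\cx)$;
\item[\rm(iv)] $S(c)\in L^p(\cx)$;
\item[\rm(v)] $S_W(c)\in L^p(\cx)$.
\end{enumerate}
In this case $f$ is unique, and the $L^p$ quasi-norms in {\rm(iii)},
{\rm(iv)} and {\rm(v)} are equivalent to $\|f\|_{\hp}$. Moreover, an
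arbitrary $h\in L^1(\cx)$ belongs to $\hone$ if and only if
$c:=\widehat h$ satisfies these conditions with $p=1$.
\end{theorem}

\begin{proof}
Lemma \ref{l4.2} shows that (i) implies (iv), and (iv) implies (v) because
$S_W(c)\le S(c)$. Suppose that (v) holds for some thick family. By Lemma
\ref{l4.3} and dominated convergence, $\sum_\psi c_\psi\psi$ converges
unconditionally both in $L^p(\cx)$ and in $\hp$. Its sum $f$ in $\hp$
satisfies $\widehat f=c$ and $\|f\|_{\hp}\ls\|S_W(c)\|_p$. Thus (v) implies
(i) and (ii).

If (ii) holds, the finite sums $\sum\pm c_\psi\psi$ are bounded in
$L^p(\cx)$. Averaging over the signs, we obtain (iii) from Khintchine's
inequality and monotone convergence.

Each $\psi\in\Psi_k$ has $L^2$ norm one, so $|\psi|\ge\mu(B_\psi)^{-1/2}$
at some point. By Theorem \ref{t3.1}(ii),
$|\psi|\ge\frac12\mu(B_\psi)^{-1/2}$ on a ball $W_\psi^*\subset B_\psi$ of
radius $\sim\delta^k$. For the constant member, take $W_\psi^*:=\cx$. This
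family is thick, and
$$S_{W^*}(c)\ls\Big(\sum_\psi|c_\psi|^2|\psi|^2\Big)^{1/2}\ls S(c).$$
So (iii) implies (v) for $(W_\psi^*)$, and hence (i). These inequalities
also give the equivalence of the quasi-norms. Uniqueness follows from
Theorem \ref{t4.4}.

Finally, let $h\in L^1(\cx)$ and $\widehat h=\widehat f$ with $f\in\hone$.
All coefficients of $g:=h-f\in L^1(\cx)$ vanish. By \eqref{e3.1}, $P_kg$
does not depend on $k$. If $\cx$ is unbounded, then
$|P_kg(x)|\ls\|g\|_1/V(x,\delta^k)\to0$ as $k\to-\infty$. If $\cx$ is
bounded, $P_kg$ is the mean of $g$, which is zero. Thus $P_kg=0$ for all
$k$. For each Lipschitz $\varphi$ with bounded support,
$P_k\varphi\to\varphi$ uniformly as $k\to\infty$, and so
$$\langle g,\varphi\rangle=\lim_{k\to\infty}\langle g,P_k\varphi\rangle
=\lim_{k\to\infty}\langle P_kg,\varphi\rangle=0.$$
Hence $h=f\in\hone$. The converse is immediate, which finishes the proof of
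Theorem \ref{t5.1}.
\end{proof}

\section{Sharpness of the Regularity and of the Range of $p$}\label{s6}

\hskip\parindent In this section we also allow quasi-metrics. Two of them
are \emph{equivalent} if their ratio is bounded above and below off the
diagonal.

\begin{definition}\label{d6.1}
Let $(\cx,\varrho,\mu)$ be a space of homogeneous type. A \emph{local
wavelet basis} is a real orthonormal basis of $L^2(\cx)$ formed by families
$\Psi_k$, $k\in\zz$, and by a constant if $\cx$ is bounded, for which there
are $\delta\in(0,1)$ and $C>0$ with the following properties. Each
$\psi\in\Psi_k$ has integral zero, vanishes outside a $\varrho$-ball
$B_\psi=B(z_\psi,C\delta^k)$, and satisfies $|\psi|\le C\mu(B_\psi)^{-1/2}$.
Each ball of radius $\delta^k$ contains $z_\psi$ for at most $C$ members
$\psi$ of $\Psi_k$. The basis is \emph{$\theta$-regular} if, in addition,
$$|\psi(x)-\psi(y)|\le C\mu(B_\psi)^{-1/2}
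\big(\varrho(x,y)/\delta^k\big)^\theta,\qquad\psi\in\Psi_k,\ x,y\in\cx.$$
We write $Q_kh:=\sum_{\psi\in\Psi_k}\langle h,\psi\rangle\psi$ and define
$S$ as in Section \ref{s4}.
\end{definition}

\begin{theorem}\label{t6.2}
Let $\theta>0$. A space of homogeneous type $(\cx,\varrho,\mu)$ has a
$\theta$-regular local wavelet basis if and only if $\varrho^\theta$ is
equivalent to a metric.
\end{theorem}

\begin{proof}
If there is such a metric, we apply Theorem \ref{t3.1} to it. Conversely,
suppose that the basis exists. Let $x\ne y$ and
$B:=B(x,\varrho(x,y)/(2A_0))$, where $A_0$ is the quasi-triangle constant.
Choose $k$, with $\delta^k\sim\varrho(x,y)$, so large that $B$ contains
$B(x,\delta^k)$ and all balls $B_\psi$ of level at least $k$ which meet it,
while $B$ misses $B(y,\delta^k)$ and all balls $B_\psi$ of level at least
$k$ which meet it. The wavelets belonging to these balls are orthogonal to
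$\chi_B$. Therefore $u:=\chi_B-\sum_{j\ge k}Q_j\chi_B$ equals $1$ almost
everywhere on $B(x,\delta^k)$ and $0$ almost everywhere on $B(y,\delta^k)$.

Up to a constant, $u=\sum_{j<k}Q_j\chi_B$. As
$|\langle\chi_B,\psi\rangle|\le\mu(B_\psi)^{1/2}$, the $\theta$-H\"older
constant of $Q_j\chi_B$ is $\ls\delta^{-j\theta}$. So $u$ has a
representative with $\theta$-H\"older constant $\ls\varrho(x,y)^{-\theta}$,
and this representative satisfies $u(x)=1$ and $u(y)=0$. It follows that
the supremum of $|v(x)-v(y)|$, over all $v$ with $\theta$-H\"older constant
at most one, is a metric equivalent to $\varrho^\theta$. This finishes the
proof of Theorem \ref{t6.2}.
\end{proof}

Now let $(\cx,d,\mu)$ be an unbounded metric measure space of homogeneous
type with $\mu(\{x\})=0$ for all $x$, as in \cite{fy}. Let $\rho(x,y)$ be
the infimum of the measures of the balls containing $x$ and $y$. By
\cite[Theorem 3]{ms}, $\rho$ is a quasi-metric which defines the same
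topology as $d$, and its balls of radius $r$ have measure $\sim r$. By
\cite[Theorem 2.1]{hyz}, $d$ and $\rho$ define the same space $\hp$, with
equivalent quasi-norms, for every $p\in(0,1]$. Put
$$\theta_*:=\sup\{\theta>0:\ \rho^\theta\text{ is equivalent to a metric}\}.$$
This is the index which governs the maximal function theory in \cite{am15}.
No regularity of the wavelets is assumed in the next theorem.

\begin{theorem}\label{t6.3}
Under these assumptions, the following are equivalent for $p\in(0,1)$:
\begin{enumerate}
\item[\rm(i)] $p>1/(1+\theta_*)$;
\item[\rm(ii)] $(\cx,\rho,\mu)$ has a local wavelet basis which is an
unconditional basis of $\hp$ and for which the equivalences of Theorem
\ref{t5.1} hold for this $p$;
\item[\rm(iii)] $(\cx,\rho,\mu)$ has a local wavelet basis such that
$\|S(\widehat a)\|_p\ls1$ for all atoms $a$.
\end{enumerate}
\end{theorem}

\begin{proof}
If (i) holds, choose $\theta>1/p-1$ and a metric equivalent to
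$\rho^\theta$. For this metric the upper dimension is $1/\theta$, so
Theorems \ref{t4.4} and \ref{t5.1} give (ii). Clearly (ii) implies (iii).

Assume (iii), and take all balls with respect to $\rho$. We show that
summability over the scales forces geometric decay, as in Datko's theorem
on semigroups \cite{d70}. Let $a\in L^2(\cx)$ have integral zero and vanish
outside $B(x,\delta^l)$. For $k\le l$, put
$$a_k:=\sum_{i<k}Q_ia=a-\sum_{i\ge k}Q_ia,\qquad
\nu_k:=\delta^{k(1/p-1/2)}\|a_k\|_2,\qquad
m_k:=\delta^{k(1/p-1/2)}\|Q_ka\|_2.$$
The second expression for $a_k$ shows that it has integral zero and
vanishes outside $B(x,C\delta^k)$. So $\|S(\widehat{a_k})\|_p\ls\nu_k$ by
(iii). Moreover, $\nu_j^p\le\sum_{i<j}\delta^{(j-i)(1-p/2)}m_i^p$.

At each level $i<k$, boundedly many coefficients of $a$ are nonzero. If
$m_i\ne0$, let $B_i$ be the ball which belongs to the largest of them. Then
$\mu(B_i)\sim\delta^i$ and $S(\widehat{a_k})\gs m_i\delta^{-i/p}$ on $B_i$.
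For a large fixed integer $s$, the sets
$B_i\setminus\bigcup_{i'\ge i+s}B_{i'}$ have measure at least $\mu(B_i)/2$,
and each point lies in at most $s$ of them. Hence, for some $C_1>1$,
$$\Sigma_k:=\sum_{j\le k}\nu_j^p\ls\sum_{i<k}m_i^p
\ls\|S(\widehat{a_k})\|_p^p,\qquad\text{and so}\qquad
\Sigma_k\le C_1\nu_k^p.$$
Thus $\Sigma_{k-1}=\Sigma_k-\nu_k^p\le(1-1/C_1)\Sigma_k$. It follows that
$\nu_k\ls\delta^{(l-k)\epsilon}\nu_l$ for some $\epsilon>0$ independent of
$a$.

Put $\theta:=1/p-1+\epsilon$. For $\psi\in\Psi_k$ with $k<l$, we obtain
$$|\langle a,\psi\rangle|\le\|a_{k+1}\|_2
\ls\delta^{(l-k)(\theta+1/2)}\|a\|_2.$$
For $k\ge l$, the same bound on $|\langle a,\psi\rangle|$ is trivial. By
duality, for every ball $B$,
$$\inf_{t\in\rr}\Big(\frac1{\mu(B)}\int_B|\psi-t|^2\,d\mu\Big)^{1/2}
\ls\delta^{-k(\theta+1/2)}\mu(B)^\theta.$$
By \cite[Theorem 4]{ms}, a function with this property agrees almost
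everywhere with one whose $\theta$-H\"older constant with respect to $\rho$
is $\ls\delta^{-k(\theta+1/2)}$. After modification on null sets, the basis
is therefore $\theta$-regular. Theorem \ref{t6.2} gives
$\theta_*\ge\theta>1/p-1$, which finishes the proof of Theorem \ref{t6.3}.
\end{proof}

\begin{remark}\label{r6.4}
On $\rr^m$ with Lebesgue measure, $n_0=m$ and $\theta_*=1/m$. So the range
in Theorem \ref{t5.1} cannot be enlarged in terms of $n_0$, even by its
endpoint. If the supremum defining $\theta_*$ is attained, the proof above
gives one basis for all $p\in(1/(1+\theta_*),1]$. If it is not attained,
the basis in Theorem \ref{t6.3}(ii) depends on $p$, and we do not know
whether this dependence can be avoided.
\end{remark}

\end{document}
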